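\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\curl}{\nabla\times}
\newcommand{\jd}{j_{\mathrm{def}}}
\newcommand{\rd}{\rho_{\mathrm{def}}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Global controllability of Vlasov--Maxwell plasmas\\ through hidden particle beams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The relativistic Vlasov--Maxwell system on the two- or three-dimensional torus is shown to be exactly controllable between smooth states of any size. The control is a particle source in an open set satisfying the geometric control condition, and the control time depends on this set alone. Two states can be joined if and only if they have the same mean magnetic field and neither is bound to lose regularity within a fixed time. Previous results were restricted to small data in two dimensions. We act on the field indirectly, through very energetic beams whose total current stays negligible while they spread over the torus and then takes a prescribed form. The resulting field carries every particle through the control zone, where it is removed.

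\begin{center}
\textbf{Keywords}\\ Vlasov--Maxwell system, exact controllability, large data, return method

\medskip
\textbf{MSC2020}\\ 35Q83, 35Q61, 93B05, 93C10, 93C20
\end{center}
\end{abstract}

\section{Introduction}

Glass and Han-Kwan \cite{GHK15} proved that the relativistic Vlasov--Maxwell system on the two-dimensional torus can be driven exactly between small states by a particle source confined to a region that meets every light ray. Whether this is possible for large states, or in three dimensions, has to our knowledge stayed open. We answer both questions under the same geometric hypothesis, with a control time that does not depend on the states. Four things stand in the way: 1) the control enters only the kinetic equation, and only locally; 2) particles may be trapped outside the control zone by their own field; 3) nothing travels faster than light, so no small-time scaling turns large data into small data; 4) a strong wave radiated from the control zone provokes a response of the plasma, and the available a priori bounds do not show that the wave dominates this response.

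Our strategy comes from Rissel's work on the Boussinesq system \cite{Rissel}. There the vorticity, on which no control acts, is steered by a very large temperature. The temperature is assembled piece by piece in the control zone, using a partition of unity and a spatially constant drift. We give the role of the temperature to very energetic particles. They move almost by rigid translation, so they can be assembled in the same way, and their current then drives the electromagnetic field. The new point is that such beams can be \emph{hidden}: they leave the plasma almost undisturbed until they are needed. Once the field is at our disposal, a second spatially constant drift carries the plasma itself through the control zone.

Let $d\in\{2,3\}$ and $\T^d=(\R/2\pi\mathbb Z)^d$, and let the speed of light be one. We consider finitely many species $\alpha$, with charges $q_\alpha\neq0$, masses $m_\alpha>0$ and velocities $\hat v_\alpha=v/\sqrt{m_\alpha^2+|v|^2}$, over a fixed background $\varrho\in C^\infty(\T^d)$. The densities $f=(f_\alpha(t,x,v))$ and the fields $E(t,x)$, $B(t,x)$ obey
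\begin{equation}\label{VM}
\begin{gathered}
\V_\alpha f_\alpha:=\partial_tf_\alpha+\hat v_\alpha\cdot\nabla_xf_\alpha+q_\alpha(E+\hat v_\alpha\times B)\cdot\nabla_vf_\alpha=G_\alpha,\\
\partial_tE-\curl B=-j[f],\qquad \partial_tB+\curl E=0,\\
\nabla\cdot E=\rho[f]-\varrho,\qquad \nabla\cdot B=0,
\end{gathered}
\end{equation}
where
\[
\rho[f]=\sum_\alpha q_\alpha\int_{\R^d}f_\alpha\dd v,\qquad j[f]=\sum_\alpha q_\alpha\int_{\R^d}\hat v_\alpha f_\alpha\dd v.
\]
If $d=2$, then $v$ and $E$ are horizontal, $B$ is vertical, and nothing depends on $x_3$. The control $G=(G_\alpha)$ is supported in an open set $\omega\subset\T^d$. Maxwell's equations force $\sum_\alpha q_\alpha\int G_\alpha\dd v=0$, so the control creates no net charge. The model of \cite{GHK15} has one species and a constant background. We assume the geometric control condition:
\begin{equation}\label{GCC}
\text{for all }(x,\theta)\in\T^d\times\mathbb S^{d-1}\text{ there is }s\geq0\text{ with }x+s\theta\in\omega.
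\end{equation}

The control of nonlinear Vlasov equations began with Glass \cite{Glass03}, who applied Coron's return method \cite{Coron} to the Vlasov--Poisson system. He obtained a local result for any control zone in two dimensions, and a global one for zones containing a closed hyperplane. The global result uses a scaling that \eqref{VM} lacks. External forces were added in \cite{GHK12}, and a local result for a kinetic-fluid model is in \cite{Moyano}. For \eqref{VM}, the paper \cite{GHK15} also controls $f$ alone when $\omega$ contains a strip, by comparison with the Vlasov--Poisson system. From these works we borrow two devices: absorbing particles in $\omega$, and representing localized charges and currents by particles. Localization along translations by a partition of unity, as used in \cite{Rissel}, goes back to Nersesyan and Rissel \cite{NR22,NR24}. Our beams are hidden by phase mixing, the mechanism behind plasma echoes \cite{GOM}. Their construction is akin to the dual of a support theorem for the light ray transform \cite{Stefanov}, and it balances an exponential cost against an exponential decay as in \cite{LR}.

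\subsection{Main result}

A \emph{state} is a triple $X=(f,E,B)$ with real-valued $f_\alpha\in C_c^\infty(\T^d\times\R^d)$ and smooth fields, satisfying the last line of \eqref{VM}. A \emph{trajectory} on $[0,T]$ is a smooth solution of \eqref{VM} with $f$ compactly supported and $G_\alpha\in C_c^\infty([0,T]\times\omega\times\R^d)$. We say that \emph{both signs occur} if $q_\alpha q_{\alpha'}<0$ for two of the species.

\begin{theorem}[Main result]\label{main}
Assume \eqref{GCC}. There are times $0<T_*<T_0$, depending only on $\omega$, such that for all $T\geq T_0$ and all states $X^0=(f^0,E^0,B^0)$ and $X^1=(f^1,E^1,B^1)$ the following are equivalent.
\begin{itemize}
\item[(a)] Some trajectory on $[0,T]$ starts at $X^0$ and ends at $X^1$.
\item[(b)] One has $\int_{\T^d}B^0=\int_{\T^d}B^1$, some trajectory on $[0,T_*]$ starts at $X^0$, and some trajectory on $[0,T_*]$ ends at $X^1$.
\end{itemize}
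Suppose in addition that both signs occur, that $f^0,f^1\geq0$, and that the trajectories in (b) can be taken with $G=0$. Then (a) holds with $f\geq0$.
\end{theorem}

Thus the conservation of $\int B$ and an unavoidable loss of regularity are the only obstructions. The second can be ruled out by the following results on \eqref{VM} in $\R^d$ with $G=0$ and $\varrho=0$.
\begin{itemize}
\item[(G2)] (Glassey and Schaeffer \cite{GS}.) For $d=2$, smooth compactly supported data with $f\geq0$ that satisfy the constraints generate a global classical solution.
\item[(G3)] (OpenAI \cite{OpenAI}.) For $d=3$ and one species, data with $0\leq f\in C_c^\infty$ that satisfy the constraints, and whose fields have finite energy and bounded derivatives of all orders, generate a global smooth solution.
\end{itemize}

\begin{theorem}\label{cor}
\begin{itemize}
\item[(i)] Let $d=2$ and $\varrho=0$, let both signs occur, and assume \eqref{GCC}. For $T\geq T_0$, any two states with nonnegative densities and the same mean magnetic field are joined by a trajectory on $[0,T]$ with $f\geq0$.
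\item[(ii)] Let $\Omega\subset\R^3$ be open and bounded, and consider one species with $\varrho=0$. There is $T_\Omega$ such that, for $T\geq T_\Omega$, the restrictions to $\Omega$ of any two data as in (G3) are joined by a smooth real-valued solution of \eqref{VM} on $[0,T]\times\Omega$ with $G=0$.
\end{itemize}
\end{theorem}

Part (ii) is global exact boundary controllability in three dimensions, the controls being the traces on $\partial\Omega$. It is the only statement here that relies on the recent preprint \cite{OpenAI}.

\begin{remark}
Small states have uncontrolled solutions on $[-T_*,T_*]$. For smooth data, Theorem~\ref{main} therefore contains the local result of \cite{GHK15} and its three-dimensional analogue. For large states over a nonzero background, or on $\T^3$, the regularity requirement in (b) is a question about the Cauchy problem, which we do not study. We also do not treat data of finite regularity, the optimal time, or sets that violate \eqref{GCC}.
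\end{remark}

\begin{remark}
The statement on nonnegativity needs both signs. If all $q_\alpha>0$ and $f\geq0$, then $|\frac{\mathrm d}{\mathrm dt}\int E|\leq\int\rho[f]=\int\varrho$, so no control time can serve all states. With a single sign, the density is therefore allowed to take negative values at intermediate times.
\end{remark}

\section{Proof of the main result}

Most of the work lies in two steps. In Section~\ref{s:beams} we show that beams can imitate the time derivative of any smooth vector field supported away from the initial and final times. In Section~\ref{s:particles} we use such a current to remove the whole plasma. Section~\ref{s:vacuum} connects any two of the resulting vacuum states, and Section~\ref{s:conclusion} assembles the pieces. Throughout, $\kappa\in C^\infty(\R;[0,1])$ is nondecreasing, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. Also, $0\leq\zeta\in C_c^\infty(\R^d)$ is radial with $\int\zeta=1$.

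\subsection{Remarks on the Vlasov--Maxwell system}

System \eqref{VM} is invariant under the time reversal
\begin{equation}\label{reverse}
(f,E,B)\longmapsto\big(f(T-t,x,-v),\,E(T-t,x),\,-B(T-t,x)\big).
\end{equation}
Call a smooth triple $(f,E,B)$, with $f$ compactly supported, a \emph{relaxed trajectory} if $\partial_tB+\curl E=0$ and $\nabla\cdot B=0$ hold everywhere, while the defects
\[
\V_\alpha f_\alpha,\qquad \jd:=\curl B-\partial_tE-j[f],\qquad \rd:=\nabla\cdot E-\rho[f]+\varrho
\]
vanish for $x$ outside a compact subset of $\omega$. The condition on $\rd$ needs checking at only one time, because
\begin{equation}\label{gauss}
\partial_t\rd=-\nabla\cdot\jd-\sum_\alpha q_\alpha\int\V_\alpha f_\alpha\dd v.
\end{equation}

\begin{theorem}\label{convert}
Let $(f,E,B)$ be a relaxed trajectory on $[0,T]$. There is a smooth $f'$, compactly supported in $[0,T]\times\omega\times\R^d$, such that $(f+f',E,B)$ is a trajectory. If $\jd$ and $\rd$ vanish near $t=0$ and $t=T$, then so does $f'$. In that case one can take $f'\geq0$ if both signs occur.
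\end{theorem}

\begin{proof}
Fix a species $\alpha$ and put $c^{-1}=d^{-1}\int v\cdot\hat v_\alpha\,\zeta\dd v$. Let $f'_\alpha=q_\alpha^{-1}(\rd+c\,\jd\cdot v)\zeta(v)$, and let the other components of $f'$ be zero. Then $\rho[f']=\rd$ and $j[f']=\jd$, so Maxwell's equations hold. Define $G$ by the first line of \eqref{VM}.

For the last claim, let $0\leq\varphi\in C_c^\infty((0,T)\times\omega)$ equal one on the supports of $\jd$ and $\rd$, and let $q_\alpha q_{\alpha'}<0$. Adding $C\varphi\zeta/|q_\alpha|$ to $f'_\alpha$ and $C\varphi\zeta/|q_{\alpha'}|$ to $f'_{\alpha'}$ changes neither $\rho$ nor $j$. For large $C$ it makes $f'$ nonnegative.
\end{proof}

Our relaxed trajectories will be sums of finitely many \emph{components} $g_l$, which are switched on and off by smooth weights $\mu_l(t)\geq0$. Each component has a species $\alpha_l$, the charge $q_l=q_{\alpha_l}$, a smooth velocity map $V_l(v)$ with $|V_l|\leq1$, and a source $S_l\in C_c^\infty([0,T]\times\omega\times\R^d)$. Given a smooth external current $J$, consider
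\begin{equation}\label{W}
\begin{gathered}
\partial_tg_l+V_l\cdot\nabla_xg_l+q_l(E+V_l\times B)\cdot\nabla_vg_l=S_l,\\
\partial_tE-\curl B=-\sum_lq_l\mu_l\int V_lg_l\dd v-J,\qquad\partial_tB+\curl E=0.
\end{gathered}
\end{equation}
Solutions are always smooth, with $g_l$ compactly supported. The \emph{carrier} of $g_l$ is the union of the forward characteristics issuing from $\{0\}\times\supp g_l(0)$ and from $\supp S_l$. It is compact and contains $\supp g_l$. A component is \emph{admissible} if its carrier lies in $\{x\in\omega\}$ at all times in $\supp\mu_l'$.

\begin{theorem}\label{stable}
Let $(g,E,B)$ solve \eqref{W} on $[0,T]$. Let $V_l^n\to V_l$ in $C^5_{\rm loc}(\R^d)$ and $J^n\to J$ in $C^0([0,T];C^5(\T^d))$, with $V_l^n$ and $J^n$ smooth and $|V_l^n|\leq1$. For large $n$, system \eqref{W} with $V_l^n$ and $J^n$, and with the same initial data, weights and sources, has a solution on $[0,T]$. The characteristics forming its carriers converge uniformly to the original ones. In particular, admissible components stay admissible for large $n$.
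\end{theorem}

\begin{proof}
The local theory is the usual one for symmetric hyperbolic systems; see \cite{Wollman,Asano} for the Vlasov--Maxwell case. A smooth solution $(g^n,E^n,B^n)$ exists for a short time. By the tame energy estimates, it persists as long as its $W^{1,\infty}$ norm is bounded. Recall that $H^5\subset W^{1,\infty}$ in dimension $2d\leq6$, and put
\[
y=\sum_l\|g^n_l-g_l\|_{H^5}^2+\|E^n-E\|_{H^5}^2+\|B^n-B\|_{H^5}^2.
\]
While $y\leq1$, the fields are bounded, so all carriers lie in a fixed ball $\{|v|\leq R_0\}$. The difference $g_l^n-g_l$ solves the perturbed transport equation with right-hand side
\[
-(V^n_l-V_l)\cdot\nabla_xg_l-q_l\big(E^n-E+V_l^n\times B^n-V_l\times B\big)\cdot\nabla_vg_l.
\]
Let $\delta_n=\sum_l\|V_l^n-V_l\|_{C^5(|v|\leq R_0+1)}+\sup_t\|J^n-J\|_{C^5}$. The commutator estimates in $H^5$ and the energy identity for Maxwell's equations give $y'\leq C(y+\delta_n^2)$, with $C$ independent of $n$. Since $y(0)=0$, for large $n$ the solution exists on $[0,T]$, and $\sup_ty\to0$. The characteristic vector fields therefore converge uniformly on compact sets to a smooth field. This gives the convergence of the characteristics, and admissibility persists by compactness.
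\end{proof}

\subsection{Steering the field through beams}\label{s:beams}

By \eqref{GCC} and compactness, there are a compact set $\K\subset\omega$ and times $0\leq s_1<\dots<s_I$ such that, for every $(x,\theta)$, one of the points $x+s_i\theta$ lies in $\K$. In particular, $|\K|\geq|\T^d|/I$. Write $\K_r$ for the closed $r$-neighbourhood of $\K$. Fix $r\in(0,1)$ with $\K_{3r}\subset\omega$, and $\chi_0\in C_c^\infty(\omega)$ equal to one on $\K_r$. Set
\[
L=s_I+1,\qquad\kappa_i(t)=\kappa\big((t-s_i)/r\big).
\]
If $\chi\in C^\infty(\T^d;[0,1])$ equals one on $\K$ and is supported in $\K_r$, then the functions
\begin{equation}\label{pi}
\pi_i(y,\theta)=\chi(y+s_i\theta)\prod_{i'<i}\big(1-\chi(y+s_{i'}\theta)\big)
\end{equation}
satisfy
\begin{equation}\label{visit}
\sum_i\pi_i=1,\qquad\supp\pi_i(\cdot,\theta)+t\theta\subset\K_{2r}\quad\text{for }t\in\supp\kappa_i'.
\end{equation}

A \emph{beam} on $[0,T]$ consists of a direction $\theta\in\mathbb S^{d-1}$, a profile $a\in C^\infty(\T^d;\R)$ and a weight $0\leq\mu\in C_c^\infty((0,T))$ such that
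\[
\supp a+t\theta\subset\omega\quad\text{for all }t\in\supp\mu'.
\]
Its current is $\mu(t)a(x-t\theta)\theta$. It describes charges that move at the speed of light and are created and absorbed in $\omega$. The next result is the core of the paper.

\begin{theorem}\label{hidden}
There is $T_1>0$, depending only on $\omega$, with the following property. For all $T>2T_1$, all $P\in C_c^\infty((T_1,T-T_1)\times\T^d;\R^d)$ and all $\varepsilon>0$, there is a finite sum $J_{\rm b}$ of currents of beams on $[0,T]$ such that
\[
\sup_{t\in[0,T]}\big\|(1-\chi_0)(J_{\rm b}-\partial_tP)(t)\big\|_{C^5(\T^d)}<\varepsilon.
\]
\end{theorem}

\begin{proof}
We use a partition of unity in $t$, a truncated Fourier series in $x$, and a shift of time. It then suffices to treat
\[
P(t,x)=p(t)e^{ik_0\cdot x}c,\qquad p\in C_c^\infty((-1,1);\mathbb C),\quad k_0\in\mathbb Z^d,\quad c\in\mathbb C^d,
\]
using beams with complex profiles and weights supported in $[-R-L,R+L]$, where $R$ depends only on $\omega$. Afterwards we take real parts and set $T_1=R+L+1$.

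Below, $N\geq\max\{10,2|k_0|\}$ is a large integer. The constants $C,C_1,C_2$ depend only on $\omega$, whereas $C_P$ may also depend on $P$. None of them depends on $N$ or $R$. We use Ehrenpreis cutoffs \cite[Theorem 1.4.2]{Hormander}: there are smooth functions $\chi_N$ on $\T^d$ and $\eta_N$ on $\R$, with values in $[0,1]$, such that
\begin{equation}\label{ehren}
\begin{gathered}
\chi_N=1\text{ on }\K,\quad\supp\chi_N\subset\K_r,\qquad\eta_N=1\text{ on }[-\tfrac18,\tfrac18],\quad\supp\eta_N\subset(-\tfrac14,\tfrac14),\\
|\partial^\gamma\chi_N|\leq(C_1N)^{|\gamma|}\ \text{ for }|\gamma|\leq7N,\qquad|\eta_N^{(n)}|\leq(C_1N)^n\ \text{ for }n\leq N.
\end{gathered}
\end{equation}

\paragraph{Step 1. Separating the frequencies.}
A plane wave that is transported at unit speed has a time frequency no larger than its space frequency. We create this situation by altering $P$ inside $\omega$. Let $\bar\chi_N\geq1/I$ be the mean of $\chi_N$, and define
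\[
\psi_N=\frac1{\bar\chi_N}\prod_{i=1}^d\prod_{m=1}^N\big(1+m^{-2}\partial_i^2\big)\chi_N,\qquad u_N=e^{ik_0\cdot x}(1-\psi_N).
\]
The function $\psi_N$ is supported in $\K_r$ and has mean one. Its Fourier coefficients vanish for $0<|k|\leq N$. Hence
\begin{equation}\label{uN}
u_N=e^{ik_0\cdot x}\ \text{ outside }\K_r,\qquad u_N=\sum_{|k|\geq N/2}\hat u_N(k)e^{ik\cdot x}.
\end{equation}
From \eqref{ehren} and $\prod_{m\geq1}(1+s^2/m^2)\leq e^{\pi s}$ for $s\geq0$, we obtain $\|\psi_N\|_{C^{10}}\leq CN^{10}e^{3\pi C_1N}$. Therefore
\begin{equation}\label{cost}
\sum_k|k|^6|\hat u_N(k)|\leq C_PN^{10}e^{3\pi C_1N}.
\end{equation}
Next, write $p(t)=\int\hat p(\tau)e^{i\tau t}\dd\tau$ and define $p_N$ by $\hat p_N(\tau)=\hat p(\tau)\eta_N(\tau/N)$. Then $p_N'\to p'$ uniformly on $\R$. By \eqref{uN},
\begin{equation}\label{first}
\sup_{t\in\R}\big\|(1-\chi_0)(p_N'u_Nc-\partial_tP)\big\|_{C^5}\longrightarrow0\quad\text{as }N\to\infty.
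\end{equation}

\paragraph{Step 2. Decomposition into translations.}
For $k\neq0$, let $\nu=k/|k|$. For each vector $\nu'$ of an orthonormal basis of $k^\perp\subset\R^d$, set
\[
\theta^\pm(z)=-z\nu\pm\sqrt{1-z^2}\,\nu'.
\]
These are unit vectors when $z\in(-1,1)$, and
\[
z\nu=-\tfrac12(\theta^++\theta^-),\qquad z\nu'=\frac{z}{2\sqrt{1-z^2}}(\theta^+-\theta^-).
\]
Enumerate them as $\theta_{k,m}$ with $1\leq m\leq2d-2$. Then $zc=\sum_mb_{k,m}(z)\theta_{k,m}(z)$. The functions $b_{k,m}$ and $\theta_{k,m}$ are holomorphic in $|z|<1$. On $|z|\leq3/4$ they satisfy $|b_{k,m}|\leq C|c|$ and $|\theta_{k,m}|+|\theta_{k,m}'|\leq C$.

From now on these functions are evaluated at $z=\tau/|k|$, where $|\tau|\leq N/4$ and $|k|\geq N/2$, so that $|z|\leq1/2$. Since $k\cdot\theta_{k,m}=-\tau$, we have the exact identity
\begin{equation}\label{exact}
p_N'(t)u_N(x)c=\sum_{k,m}i|k|\hat u_N(k)\int\hat p_N(\tau)\,b_{k,m}\,e^{ik\cdot(x-t\theta_{k,m})}\,\theta_{k,m}\dd\tau.
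\end{equation}

\paragraph{Step 3. Creating and absorbing the waves.}
Take $\chi=\chi_N$ in \eqref{pi}, and put
\begin{gather*}
\beta_0(t,x,\theta)=\sum_i\kappa_i(t)\pi_i(x-t\theta,\theta),\\
\beta(t,x,\theta)=\beta_0(t+R+L,x,\theta)\big(1-\beta_0(t-R,x,\theta)\big).
\end{gather*}
We have $\beta_0=0$ for $t\leq0$ and $\beta_0=1$ for $t\geq L$. Thus $\beta=1$ for $|t|\leq R$ and $\beta=0$ for $|t|\geq R+L$. Moreover, $\beta$ is the sum over $i$ and $i'$ of the terms
\[
\kappa_i(t+R+L)\big(1-\kappa_{i'}(t-R)\big)\;\pi_i\big(x-(t+R+L)\theta,\theta\big)\,\pi_{i'}\big(x-(t-R)\theta,\theta\big).
\]
By \eqref{visit}, $\beta(t,x,\theta)e^{ik\cdot(x-t\theta)}\theta$ is therefore a finite sum of beam currents.

Let $J_N$ be the right-hand side of \eqref{exact} with the factor $\beta(t,x,\theta_{k,m})$ inserted under the integral. Truncating the sum over $k$ and replacing the integrals by Riemann sums approximates $J_N$, in the norm $\sup_t\|\cdot\|_{C^5}$, by finite sums of beam currents. In view of \eqref{first}, it remains to show that
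\begin{equation}\label{error}
\begin{gathered}
J_N-p_N'u_Nc=\sum_{k,m}i|k|\hat u_N(k)e^{ik\cdot x}\int e^{i\tau t}F_{k,m}(\tau;t,x)\dd\tau,\\
F_{k,m}=\hat p_N\,b_{k,m}\,\big(\beta(t,x,\theta_{k,m})-1\big)\,\theta_{k,m},
\end{gathered}
\end{equation}
tends to zero in this norm. The difference vanishes for $|t|\leq R$.

\paragraph{Step 4. Estimates.}
Say that a function $F$ on $[-N/4,N/4]$ has \emph{type} $(M,A)$ if $|F^{(n)}|\leq MA^n$ for $0\leq n\leq N$. By the Leibniz rule, a product of functions of types $(M,A)$ and $(M',A')$ has type $(MM',A+A')$. We examine the factors of $F_{k,m}$.

First, $\hat p$ has type $(C_P,1)$, since $\supp p\subset[-1,1]$. By \eqref{ehren}, $\eta_N(\tau/N)$ has type $(1,C_1)$.

Second, fix $\tau_0\in[-N/4,N/4]$ and $1\leq n\leq N$. On the complex disc $|\tau-\tau_0|\leq n/16$ we have $|\tau|/|k|\leq5/8$. Cauchy's estimate on this disc, together with $n!\leq n^n$, shows that $b_{k,m}$ and $\theta_{k,m}$ have type $(C_P,16)$.

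Third, consider
\[
F(\tau)=(\partial^\gamma\chi_N)\big(x-\sigma\theta_{k,m}(\tau/|k|)\big),\qquad|\gamma|\leq5,\quad|\sigma|\leq L.
\]
Let $y_0$ be the argument of $\partial^\gamma\chi_N$ at $\tau=\tau_0$. The value $F^{(n)}(\tau_0)$ is unchanged if $\partial^\gamma\chi_N$ is replaced by its Taylor polynomial $Q$ of degree $N$ at $y_0$. By \eqref{ehren},
\[
|Q(y)|\leq(C_1N)^{|\gamma|}e^{3C_1N|y-y_0|}\quad\text{for }y\in\mathbb C^d.
\]
On the disc above, the argument stays within $Cn/N$ of $y_0$. Cauchy's estimate gives $|F^{(n)}(\tau_0)|\leq(C_1N)^{|\gamma|}(16e^{C})^n$. So $F$ has type $(CN^{|\gamma|},C)$.

Now fix $t$ with $|t|\geq R$. Either $\beta=0$, or one of its two factors equals one and the other involves $\beta_0$ at a time in $[0,L]$. In the second case, $\beta$ is a polynomial in at most $I$ functions $\chi_N(x-\sigma\theta)$ with $|\sigma|\leq L$. Its degree and coefficients are bounded in terms of $I$. It follows that $\partial_x^\gamma F_{k,m}$ has type $(C_PN^5,C_2)$ for $|\gamma|\leq5$, uniformly in $k,m,t,x$ and $R$.

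We integrate by parts $N$ times in \eqref{error}. There are no boundary terms, because $\hat p_N$ is supported in $(-N/4,N/4)$. Using \eqref{cost}, we find
\[
\sup_{t\in\R}\|J_N-p_N'u_Nc\|_{C^5}\leq C_PN^{16}\big(C_2e^{3\pi C_1}/R\big)^N.
\]
This tends to zero for $R=2C_2e^{3\pi C_1}$, a number that depends only on $\omega$.
\end{proof}

Beams are idealized objects. We now replace them by particles of large momentum.

\begin{theorem}\label{real}
Let $(g,E,B)$ solve \eqref{W} on $[0,T]$ with admissible components and $V_l=\hat v_{\alpha_l}$. Let $J=J_{\rm b}+J_\omega$, where $J_{\rm b}$ is a finite sum of beam currents and $J_\omega\in C_c^\infty((0,T)\times\omega;\R^d)$. Put $f_\alpha=\sum_{\alpha_l=\alpha}\mu_lg_l$. Assume that at $t=0$ one has $\nabla\cdot B=0$ and $\rd\in C_c^\infty(\omega)$.

Then there is a relaxed trajectory $(\tilde f,\tilde E,\tilde B)$ with the same initial values as $(f,E,B)$ and with $\jd=J_\omega$. It has the form $\tilde f_\alpha=\sum_{\alpha_l=\alpha}\mu_l\tilde g_l$, with $\V_{\alpha_l}\tilde g_l=S_l$, and its components are of two kinds.
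\begin{itemize}
\item The old components keep their initial data, weights and sources.
\item The new components have the weights of the beams and no sources. Their particles stay as close as we wish to the straight lines of the beams. They are nonnegative if both signs occur.
\end{itemize}
A beam whose profile $a$ has one sign yields one new component, of total charge $\int a$.
\end{theorem}

\begin{proof}
Write each profile as $(a+C\varphi)-C\varphi$, where $\varphi\geq0$ equals one on $\supp a$ and has a slightly larger support. We may thus assume that every profile has one sign. For a beam $(\theta,a,\mu)$, choose a species with $q_\alpha a\geq0$ if there is one, and any species otherwise. Introduce a component with weight $\mu$, no source and constant velocity map $V\equiv\theta$, by solving
\[
\partial_tg+\theta\cdot\nabla_xg+q_\alpha(E+\theta\times B)\cdot\nabla_vg=0,\qquad g(0,x,v)=q_\alpha^{-1}a(x)\zeta(v).
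\]
Integration in $v$ gives $q_\alpha\int g\dd v=a(x-t\theta)$. So this component carries exactly the current of the beam, and it is admissible. The enlarged family solves \eqref{W} with $J=J_\omega$ and the same fields.

Now replace each constant velocity map by $V^n(v)=\hat v_\alpha(n\theta+v)$, which converges to $\theta$ in $C^5_{\rm loc}$. For large $n$, Theorem~\ref{stable} provides a solution with admissible components. For each new component, $\tilde g(t,x,v)=g^n(t,x,v-n\theta)$ solves $\V_\alpha\tilde g=0$ in the fields of that solution, and it has the same current as $g^n$. For the old components put $\tilde g_l=g_l^n$. Then
\[
\V_\alpha\tilde f_\alpha=\sum_{\alpha_l=\alpha}(\mu_l'\tilde g_l+\mu_lS_l)
\]
is compactly supported in $\omega$, and $\jd=J_\omega$. The condition on $\rd$ follows from \eqref{gauss}.
\end{proof}

\subsection{Controlling the particles}\label{s:particles}

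A \emph{vacuum state} is a triple $(0,E,B)$ of smooth functions with $\nabla\cdot B=0$ and $\nabla\cdot E+\varrho\in C_c^\infty(\omega)$. Set
\[
T_*=T_1+1,\qquad t_2=T_1+2,\qquad t_3=t_2+L,\qquad T_2=t_3+1+T_1.
\]

\begin{theorem}\label{evacuate}
Let $(f^\circ,E^\circ,B^\circ)$ be a trajectory on $[0,T_*]$ with control $G^\circ$ and initial state $X^0$. There is a relaxed trajectory on $[0,T_2]$ from $X^0$ to a vacuum state, with $\jd=0$ and $\rd=0$ near $t=0$, and with $f=0$ and $\jd=0$ near $t=T_2$. If both signs occur, $f^0\geq0$ and $G^\circ=0$, then $f\geq0$.
\end{theorem}

\begin{proof}
We first prescribe a field that removes the plasma. Then we compute the current it requires and let the beams supply it.

\paragraph{Step 1. A uniform drift.}
Let $\xi(t)=1-\kappa(t-T_1)$. For $\Lambda>0$ and $t\geq0$, define
\[
E^\sharp=\xi E^\circ+\Lambda\kappa'(t-T_*)e_1,\qquad B^\sharp=B^0-\int_0^t\curl E^\sharp\dd s,\qquad S=\xi G^\circ,
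\]
where products with $\xi$ are extended by zero beyond $T_*$. The field $B^\sharp$ is bounded and does not depend on $\Lambda$. Let $f^\sharp$ solve the linear equations $\V_\alpha f^\sharp_\alpha=S_\alpha$ in these fields, with initial value $f^0$. For $t\leq T_1+1/3$, the triple $(f^\sharp,E^\sharp,B^\sharp)$ coincides with the given trajectory.

Consider a characteristic issuing from $\{0\}\times\supp f_\alpha^0$ or from $\supp S_\alpha$. It starts before time $T_*$, and it satisfies $\dot v=q_\alpha(E^\sharp+\hat v_\alpha\times B^\sharp)$. Hence $|v(t)-q_\alpha\Lambda e_1|$ is bounded on $[t_2,t_3]$, uniformly in $\Lambda$ and in the characteristic. On this interval $\dot x=\theta_\alpha+O(1/\Lambda)$, where $\theta_\alpha=\operatorname{sgn}(q_\alpha)e_1$. We fix $\Lambda$ so large that all these characteristics obey
\begin{equation}\label{straight}
|x(t)-x(t_2)-(t-t_2)\theta_\alpha|\leq r\quad\text{for }t\in[t_2,t_3].
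\end{equation}

\paragraph{Step 2. Absorption.}
Take $\chi=\chi_1$ in \eqref{pi}. Let $\Pi_{\alpha,i}$ be constant along the characteristics of species $\alpha$, with $\Pi_{\alpha,i}(t_2,x,v)=\pi_i(x,\theta_\alpha)$. These functions are smooth and nonnegative, and $\sum_i\Pi_{\alpha,i}=1$. For $l=(\alpha,i)$, define
\[
g_l=\Pi_{\alpha,i}f_\alpha^\sharp,\qquad S_l=\Pi_{\alpha,i}S_\alpha,\qquad V_l=\hat v_\alpha,\qquad\mu_l(t)=1-\kappa_i(t-t_2).
\]
Then $\V_\alpha g_l=S_l$. All weights equal one for $t\leq t_2$ and vanish for $t\geq t_3$. On the carrier of $g_l$ we have $x(t_2)\in\supp\pi_i(\cdot,\theta_\alpha)$. By \eqref{visit} and \eqref{straight}, the carrier lies in $\{x\in\K_{3r}\}$ at all times in $\supp\mu_l'$. So the components are admissible.

\paragraph{Step 3. The required current.}
Set
\begin{gather*}
j^\sharp=\sum_lq_l\mu_l\int V_lg_l\dd v,\\
P(t)=\big(1-\kappa(t-t_3)\big)\int_0^t\big(\curl B^\sharp-\partial_tE^\sharp-j^\sharp\big)\dd s.
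\end{gather*}
The integrand vanishes for $s\leq T_1+1/3$. Hence $P\in C_c^\infty((T_1,T_2-T_1)\times\T^d;\R^d)$. Let $(\bar E,\bar B)$ solve the linear Maxwell evolution equations on $[0,T_2]$ with current $j^\sharp+\partial_tP$ and data $(E^0,B^0)$. It coincides with $(E^\sharp,B^\sharp)$ on $[0,t_3]$. Beyond $t_3$, redefine the $g_l$ by transporting them in the fields $(\bar E,\bar B)$. This does not change $j^\sharp$, because the weights vanish there. We have obtained a solution of \eqref{W} on $[0,T_2]$ with $J=\partial_tP$ and admissible components.

\paragraph{Step 4. Supplying the current.}
Take $J_{\rm b}$ from Theorem~\ref{hidden}, and put $J_\omega=\chi_0(\partial_tP-J_{\rm b})$. Then $J_\omega\in C_c^\infty((0,T_2)\times\omega;\R^d)$ and
\[
J_{\rm b}+J_\omega-\partial_tP=(1-\chi_0)(J_{\rm b}-\partial_tP).
\]
For small $\varepsilon$, Theorem~\ref{stable} gives a solution of \eqref{W} with $J=J_{\rm b}+J_\omega$ and admissible components. Theorem~\ref{real} turns it into a relaxed trajectory starting at $X^0$.

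Near $T_2$, all weights and $J_\omega$ vanish. Near $t=0$, we have $\jd=0$ and $\V_\alpha f_\alpha=G_\alpha^\circ$, so $\rd=0$ there by \eqref{gauss}. Under the sign assumptions, every component is transported without source from nonnegative data, and thus $f\geq0$.
\end{proof}

\subsection{Controlling the field in vacuum}\label{s:vacuum}

We use the exact controllability of the scalar wave equation \cite{RT,BLR}, in the version with smooth controls \cite{DL,EZ}. Under \eqref{GCC}, there is $T_{\rm w}>0$ such that for all $Z_0,Z_1\in C^\infty(\T^d)$ one can find $\Sigma\in C_c^\infty((0,T_{\rm w})\times\omega)$ for which the solution of
\begin{equation}\label{wave}
\partial_t^2Z-\Delta Z=\Sigma,\qquad(Z,\partial_tZ)(0)=(0,0)
\end{equation}
satisfies $(Z,\partial_tZ)(T_{\rm w})=(Z_0,Z_1)$. This alone does not suffice. Currents in $\omega$ cannot change the flux of $E$ through a closed hypersurface that avoids $\omega$, so charge has to be carried across.

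\begin{theorem}\label{vacuum}
Let $T\geq T_3:=T_{\rm w}+9$. Any two vacuum states $(0,E^0,B^0)$ and $(0,E^1,B^1)$ with $\int B^0=\int B^1$ are joined by a relaxed trajectory on $[0,T]$, with $f=0$ and $\jd=0$ near both endpoints. If both signs occur, then $f\geq0$.
\end{theorem}

\begin{proof}
Let $\mathcal N$ be the space of all sums $W+E_\omega$, where $W$ is smooth and divergence-free with zero mean, and $E_\omega\in C_c^\infty(\omega;\R^d)$. Let $D,D'\subset\R^d$ be open balls whose closures project into $\omega$. A \emph{bridge} of type $(c,D,D')$ is the periodization of a field $Y\in C_c^\infty(\R^d;\R^d)$ such that
\[
\nabla\cdot Y=h-h',\qquad h\in C_c^\infty(D),\quad h'\in C_c^\infty(D'),\quad\int h=\int h'=c.
\]
We recall that a test function with zero integral, on a ball or on $\R^d$, is the divergence of a test field on the same set. Two bridges of the same type therefore differ by an element of $\mathcal N$. Indeed, after correcting the difference of the two fields inside $D$ and $D'$, we are left with a compactly supported divergence-free field on $\R^d$, and such a field has zero integral.

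\paragraph{Step 1. Decomposing the difference.}
We claim that $E^0-E^1$ is, modulo $\mathcal N$, a finite sum of bridges between balls whose centres are at a distance in $(0,2\pi]$. Fix one ball $D_0$ as above and $h_0\in C_c^\infty(D_0)$ with integral one. The function $\nabla\cdot(E^0-E^1)$ belongs to $C_c^\infty(\omega)$ and has zero mean. Write it as the periodization of a finite sum $\sum_ih_i$ with $h_i\in C_c^\infty(D_i)$. We may choose the lifts $D_i$ at the required distance from $D_0$.

Subtract from $E^0-E^1$ the bridges with divergences $h_i-(\int h_i)h_0$. Since $\sum_i\int h_i=0$, the remainder is divergence-free. A bridge with divergence $c\,(h_0-h_0(\cdot-2\pi e_m))$ is divergence-free on $\T^d$, and its integral is $-\int x\,\nabla\cdot Y\dd x=2\pi c\,e_m$. Subtracting $d$ bridges of this kind removes the mean, which proves the claim.

\paragraph{Step 2. Carrying charge.}
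For each bridge of type $(c,D,D')$ in this sum, let $y,y'$ be the centres of the balls, and put $\ell=|y'-y|$ and $\theta=(y'-y)/\ell$. Choose a beam on $[0,8]$ with direction $\theta$ as follows. Its profile is a narrow bump of one sign and of integral $c$, centred at $y-\theta$. Its weight rises from $0$ to $1$ in a short interval around $t=1$ and returns to $0$ in a short interval around $t=1+\ell$. The bump lies inside $D$ during the first interval and inside $D'$ during the second.

Solve the linear Maxwell equations from $(E^0,B^0)$ with the current of these beams. Then apply Theorem~\ref{real}, with no old components and with $J_\omega=0$. Lift one of the new components to $\R^d$, keeping a single copy of its bump. Its charge and current densities satisfy $\partial_t\rho+\nabla\cdot j=0$ and $\int\rho\dd x=c$. Hence
\[
\nabla\cdot\int_0^8\mu j\dd t=\int_0^8\mu'\rho\dd t.
\]
As the particles stay close to the straight lines, $\int_0^8\mu j\dd t$ defines a bridge of exactly the type $(c,D,D')$. By Step 1, the relaxed trajectory satisfies $\int_0^8j[f]\dd t-(E^0-E^1)\in\mathcal N$. Amp\`ere's law gives
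\[
E(8)=E^0+\curl\int_0^8B\dd t-\int_0^8j[f]\dd t,
\]
and so $E(8)-E^1\in\mathcal N$. Write $E(8)-E^1=W+E_\omega$ accordingly.

\paragraph{Step 3. Correcting the field.}
On $[8,T]$ take $f=0$. Let $(E',B')$ continue the fields with the current $\kappa'(t-8)E_\omega$. Then
\[
W_0=E^1-E'(T),\qquad W_1=B^1-B'(T)
\]
are divergence-free and have zero mean. Put $Z_0=(-\Delta)^{-1}W_0$ and $Z_1=(-\Delta)^{-1}\curl W_1$, which take values in $\R^d$. Apply \eqref{wave} componentwise on $[T-T_{\rm w},T]$, and extend $Z$ and $\Sigma$ by zero to earlier times. The fields derived from the Hertz potential $Z$,
\[
E''=\curl(\curl Z)-\Sigma,\qquad B''=\curl\partial_tZ,
\]
satisfy
\[
\partial_tB''+\curl E''=0,\qquad\partial_tE''-\curl B''=-\partial_t\Sigma,\qquad(E'',B'')(T)=(W_0,W_1).
\]
Thus $(0,E'+E'',B'+B'')$ completes the relaxed trajectory.
\end{proof}

\subsection{Conclusion}\label{s:conclusion}

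Put $T_0=2T_2+T_3$, which depends only on $\omega$, and let $T\geq T_0$. In Theorem~\ref{main}, (a) implies (b) by restriction, because $\int B$ is conserved. Now assume (b).

\paragraph{Step 1. Removing the plasma.}
Theorem~\ref{evacuate} gives a relaxed trajectory on $[0,T_2]$ from $X^0$ to a vacuum state.

\paragraph{Step 2. Building the target.}
Reverse, by \eqref{reverse}, the trajectory that ends at $X^1$. Apply Theorem~\ref{evacuate} to it, and reverse the result. This gives a relaxed trajectory on $[T-T_2,T]$ from a second vacuum state to $X^1$.

\paragraph{Step 3. Joining the pieces.}
The two vacuum states have the same mean magnetic field. Theorem~\ref{vacuum} connects them on $[T_2,T-T_2]$. Near each junction, $f=0$ and the fields solve Maxwell's evolution equations without current, so the concatenation is smooth. Its defects $\jd$ and $\rd$ vanish near $t=0$ and $t=T$. Theorem~\ref{convert} turns it into a trajectory from $X^0$ to $X^1$. Under the additional sign assumptions, every step preserves $f\geq0$. This proves Theorem~\ref{main}.

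\paragraph{Step 4. Proof of Theorem~\ref{cor}.}
For (i), lift a state to $\R^2$ and multiply it by a cutoff $\varphi$ that equals one near a large closed disc. The error $\nabla\varphi\cdot E$ in Gauss's law is a difference of two nonnegative test functions supported outside the disc. We remove it by adding particles of the two signs there. By (G2), these data have a global classical solution, which is smooth by the continuation criterion recalled in the proof of Theorem~\ref{stable}. Since $|\hat v_\alpha|<1$, the solution in the domain of determinacy of the disc depends only on the data in the disc. Letting the radius grow, we obtain a periodic solution with $G=0$ for all $t\geq0$. By \eqref{reverse}, the same holds for $t\leq0$. So Theorem~\ref{main} applies, including its last assertion.

For (ii), the scaling $(f,E,B)\mapsto(\lambda^2f,\lambda E,\lambda B)(\lambda t,\lambda x)$ lets us assume that $\Omega\subset\{|x|<1\}$. The set $\omega=\T^3\setminus\{|x|\leq1\}$ satisfies \eqref{GCC}. Let $(f,E,B)$ be the solution given by (G3) for the first datum. Choose a smooth $A^0$ with $\curl A^0=B(0)$, and put $A=A^0-\int_0^tE\dd s$. Let $\varphi\in C_c^\infty(\{|x|<2\})$ equal one near $\{|x|\leq1\}$. Then
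\[
\big(\varphi f,\ \varphi E,\ \curl(\varphi A)\big)
\]
is a relaxed trajectory on $[0,T_*]\times\T^3$ with zero mean magnetic field. By Theorem~\ref{convert}, it can be changed inside $\omega$ into a trajectory. Its initial state agrees with the first datum on $\Omega$. In the same way, using \eqref{reverse}, we find a trajectory whose final state agrees with the second datum on $\Omega$. Theorem~\ref{main} joins these two states, and we restrict the resulting trajectory to $\Omega$. \qed

\begin{thebibliography}{99}\small

\bibitem{Asano} K. Asano, On local solutions of the initial value problem for the Vlasov--Maxwell equation, \emph{Comm. Math. Phys.} 106 (1986), 551--568.

\bibitem{BLR} C. Bardos, G. Lebeau and J. Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, \emph{SIAM J. Control Optim.} 30 (1992), 1024--1065.

\bibitem{Coron} J.-M. Coron, \emph{Control and nonlinearity}, American Mathematical Society, 2007.

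\bibitem{DL} B. Dehman and G. Lebeau, Analysis of the HUM control operator and exact controllability for semilinear waves in uniform time, \emph{SIAM J. Control Optim.} 48 (2009), 521--550.

\bibitem{EZ} S. Ervedoza and E. Zuazua, A systematic method for building smooth controls for smooth data, \emph{Discrete Contin. Dyn. Syst. Ser. B} 14 (2010), 1375--1401.

\bibitem{Glass03} O. Glass, On the controllability of the Vlasov--Poisson system, \emph{J. Differential Equations} 195 (2003), 332--379.

\bibitem{GHK12} O. Glass and D. Han-Kwan, On the controllability of the Vlasov--Poisson system in the presence of external force fields, \emph{J. Differential Equations} 252 (2012), 5453--5491.

\bibitem{GHK15} O. Glass and D. Han-Kwan, On the controllability of the relativistic Vlasov--Maxwell system, \emph{J. Math. Pures Appl.} 103 (2015), 695--740.

\bibitem{GS} R. Glassey and J. Schaeffer, The relativistic Vlasov--Maxwell system in two space dimensions, Parts I and II, \emph{Arch. Rational Mech. Anal.} 141 (1998), 331--354 and 355--374.

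\bibitem{GOM} R. W. Gould, T. M. O'Neil and J. H. Malmberg, Plasma wave echo, \emph{Phys. Rev. Lett.} 19 (1967), 219--222.

\bibitem{Hormander} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, 2nd ed., Springer, 1990.

\bibitem{LR} G. Lebeau and L. Robbiano, Contr\^ole exact de l'\'equation de la chaleur, \emph{Comm. Partial Differential Equations} 20 (1995), 335--356.

\bibitem{Moyano} I. Moyano, Local null-controllability of the 2-D Vlasov--Navier--Stokes system, arXiv:1607.05578.

\bibitem{NR22} V. Nersesyan and M. Rissel, Localized and degenerate controls for the incompressible Navier--Stokes system, arXiv:2212.01221.

\bibitem{NR24} V. Nersesyan and M. Rissel, Global controllability of Boussinesq flows by using only a temperature control, arXiv:2404.09903.

\bibitem{OpenAI} OpenAI, Global classical solutions of the three-dimensional relativistic Vlasov--Maxwell system, preprint, September 2026, \texttt{github.com/openai/math}.

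\bibitem{RT} J. Rauch and M. Taylor, Exponential decay of solutions to hyperbolic equations in bounded domains, \emph{Indiana Univ. Math. J.} 24 (1974), 79--86.

\bibitem{Rissel} M. Rissel, Global controllability of Boussinesq channel flows only through the temperature, arXiv preprint, November 2024.

\bibitem{Stefanov} P. Stefanov, Support theorems for the light ray transform on analytic Lorentzian manifolds, \emph{Proc. Amer. Math. Soc.} 145 (2017), 1259--1274.

\bibitem{Wollman} S. Wollman, An existence and uniqueness theorem for the Vlasov--Maxwell system, \emph{Comm. Pure Appl. Math.} 37 (1984), 457--462.

\end{thebibliography}
\end{document}
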